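# Searching with Near-Circulant Gram Matrices: The Second-Order Term of Quantum Ordered Search

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quantum computer can search a sorted list of length $n$ exactly with $\frac1\pi\ln n+o(\log n)$ comparisons, and the adversary method shows that $\frac1\pi\ln n-O(1)$ are necessary. That method cannot prove more, and its bound loses a constant factor once errors are allowed. We prove that for every fixed error probability in $[0,1/2]$ the query complexity is
$$\frac1\pi\ln n+\Theta\big((\ln n)^{1/3}\big).$$
The leading constant remains $1/\pi$ for every fixed error below $1$. For smaller query budgets, we find the exact exponent of the best success probability. The algorithms share a device with near-circulant splitting: dominate a Gram matrix by a shift-invariant one, and absorb the difference with a matrix square root.

## 1. Introduction

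In ordered search, an unknown index $j\in\{0,\dots,n-1\}$ must be found by asking questions of the form "is $i\ge j$?". Let $Q_\varepsilon(n)$ be the least number of quantum queries that finds $j$ with probability at least $1-\varepsilon$ on every input. Throughout,
$$L=\frac{\ln n}{\pi}.$$

The best lower bound so far comes from the adversary method. Høyer, Neerbek, and Shi [10] proved
$$Q_\varepsilon(n)\ \ge\ \Big(1-2\sqrt{\varepsilon(1-\varepsilon)}\Big)\frac{H_n-1}{\pi}\tag{ADV}$$
for $\varepsilon\le1/2$, where $H_n$ is the harmonic number. This is $L-O(1)$ for exact algorithms. At the standard error $\varepsilon=1/3$, however, the prefactor is below $0.06$. Childs and Lee [6] showed that no additive adversary bound, even with negative weights, exceeds $L+O(1)$.

The best upper bound is recent. Carolan and Childs [3] proved
$$Q_0(n)\le L+o(\log n),\tag{CC}$$
which determines the leading constant for exact algorithms.

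Two questions remain. Is $Q_0(n)-L$ bounded, as the corresponding remainder is for binary search, and if not, how fast does it grow? Can an algorithm that is allowed to err beat the constant $1/\pi$? We answer both:
$$
\begin{aligned}
Q_\varepsilon(n)&=L+\Theta(L^{1/3})&&\text{for fixed }\varepsilon\in[0,1/2],\\
|Q_\varepsilon(n)-L|&=O(L^{1/3})&&\text{for fixed }\varepsilon\in[0,1).
\end{aligned}\tag{1}
$$

### 1.1. Near-circulant Gram matrices

What an algorithm knows at a given time is described by the Gram matrix $M$ of its $n$ possible states. Initially every entry of $M$ is $1$. An exact algorithm has finished when $M=I$.

A comparison depends only on $i-j$, so the problem is shift-invariant apart from the two ends of the list. We therefore use Gram matrices that are finite sections of convolution operators on $\mathbb Z$, the infinite counterparts of circulant matrices. The basic example is $(r^{|j-j'|})$ with $|r|<1$, whose Fourier symbol is
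$$\frac{1-r^2}{(1-r)^2+4r\sin^2(\theta/2)}.$$
It inverts a linear combination of the identity and the discrete Laplacian. Our exact algorithm moves through mixtures of these matrices, from $r$ near $1$ to $r=0$.

### 1.2. The main method

Ryu, Ko, and Won [13] replace an inconvenient matrix $A^TA$ by a circulant majorant $M$. Up to scaling, their analysis appends the block $B=(M-A^TA)^{1/2}$ to $A$, so that the enlarged operator has Gram matrix exactly $M$. An approximate method thereby becomes an exact method in a larger space.

We use a similar step for a query. The columns of $A$ are the parts of the states that are sent to the oracle, and the columns of $B$ wait in an idle register. Write the symbols before and after the query as $\operatorname{Re}F$ and $\operatorname{Re}\tilde F$, with $F,\tilde F$ analytic in the unit disc. For a suitable $A$, the domination $M\succeq A^*A$ follows from
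$$|F-\tilde F|\ \le\ \operatorname{Re}F+\operatorname{Re}\tilde F\qquad\text{on the unit circle.}\tag{STEP}$$
A chain of functions satisfying (STEP) thus gives an algorithm, and slack in the inequality causes no error.

*Remark.* Conversely, every algorithm produces a chain satisfying (STEP). Our lower bounds use this direction and assume no symmetry of the algorithm.

### 1.3. Prior work and contributions

Farhi, Goldstone, Gutmann, and Sipser [8] introduced translation-invariant search algorithms and described them by chains of nonnegative trigonometric polynomials. Condition (STEP) is a version of their constraint on $\mathbb Z$. Numerical solutions of their program gave $0.433\log_2n$ queries [5] and then $0.390\log_2n$ [4]. The latter paper also shows that translation-invariant algorithms are optimal. Ben-Or and Hassidim [2] obtained about $0.323\log_2n$ expected queries with zero error.

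Carolan and Childs [3] reached the constant $1/\pi$ with two algorithms, one from a continuum relaxation and one from an analytic solution of the program of [8]. Our two constructions are of the same general kinds. The constant $1/\pi$ in the upper bound is their result.

The majorize-and-pad step is written in the same square-root form as in [13], which builds on O'Connor and Vandenberghe [12]. In query complexity, the idle block corresponds to the null-query variable of Barnum, Saks, and Szegedy [1].

The lower bound draws on three known ideas. Exponential progress measures appear in Špalek's multiplicative adversary method [14]. Our one-step moment bound is the Helson–Szegő argument [9] for a power weight. Lemma 8 is a Cramér–Rao type inequality in Hellinger form.

Our main contribution is (1). To our knowledge, it includes the first lower bound for ordered search that exceeds the adversary bound by an unbounded amount. It also gives the first lower bound with constant $1/\pi$ at fixed positive error. A further contribution is the success exponent in Section 4.2.

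## 2. Definitions and preliminaries

The state space is $\ell^2(\mathbb Z)\otimes\mathcal W$, with a workspace $\mathcal W$. The oracle $O_j$ multiplies $|i\rangle\otimes\mathcal W$ by $-1$ if $i\ge j$, and by $1$ otherwise. Negative indices are *idle*. Indices outside the list receive input-independent phases, and only $n$ vectors matter at any time. This model is therefore equivalent to the usual finite-dimensional one.

A $k$-query algorithm starts from a unit vector $\psi_j^0=\psi^0$ and sets $\psi_j^t=U_tO_j\psi_j^{t-1}$, with input-independent unitaries $U_t$. It ends with a projective measurement $(\Pi_j)$. Its success probability is $\min_j\|\Pi_j\psi_j^k\|^2$. Let $P(n,k)$ be the supremum of this quantity over $k$-query algorithms.

Two finite families with the same Gram matrix differ by a unitary. We write $M\to\tilde M$ if one query turns some family of unit vectors with Gram matrix $M$ into a family with Gram matrix $\tilde M$. Such steps can be concatenated.

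For an even integrable function $S$ on the circle, define the $n\times n$ matrix
$$T(S)_{jj'}=\frac1{2\pi}\int_{-\pi}^{\pi}S(\theta)e^{i(j'-j)\theta}\,d\theta .$$
If $S\ge0$, then $T(S)\succeq0$. A function $F$ is *admissible* if it is analytic near the closed unit disc, has real Taylor coefficients, and satisfies $F(0)=1$ and $\operatorname{Re}F\ge0$ on the circle.

We use three standard facts about Hardy spaces [7].

- Every $f\in H^1$ factors as $g_1g_2$, where $g_1,g_2\in H^2$ and $|g_1|^2=|g_2|^2=|f|$ almost everywhere on the circle.
- The boundary mean of $f\in H^1$ is $f(0)$.
- A function in $H^1$ with square-integrable boundary values belongs to $H^2$.

For $z=e^{i\theta}$ with $0<\theta<\pi$, define the *log-frequency* $v$ and the probability density $K$ by
$$v=\ln\tan(\theta/2),\qquad K(v)=\frac{\operatorname{sech}v}{\pi}.$$
Then $d\theta/\pi=K(v)\,dv$ and $(1-z)/(1+z)=-ie^v$. For $|\alpha|<1$ we have $\int e^{\alpha v}K(v)\,dv=\sec(\pi\alpha/2)$.

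For $u\in\mathbb R$, put
$$F_u(z)=\frac{1+rz}{1-rz},\qquad r=\frac{1-e^u}{1+e^u}.$$
Then $T(\operatorname{Re}F_u)=(r^{|j-j'|})$ and $F_0=1$. Substitution gives
$$F_u(e^{i\theta})=\frac{1-ie^{u+v}}{e^u-ie^v}=\cosh v\,\big[\operatorname{sech}(v-u)+i\tanh(v-u)\big]-i\sinh v.\tag{2}$$
For a compactly supported probability measure $\mu$, the function $F_\mu=\int F_u\,d\mu(u)$ is admissible.

For admissible functions, squaring shows that (STEP) is equivalent to
$$|\operatorname{Im}(F-\tilde F)|\le2\sqrt{\operatorname{Re}F\cdot\operatorname{Re}\tilde F}.\tag{3}$$
By (2), the pair $F_\mu,F_{\tilde\mu}$ satisfies it exactly when
$$|\tanh*(\mu-\tilde\mu)|\le2\sqrt{(\operatorname{sech}*\mu)(\operatorname{sech}*\tilde\mu)}\qquad\text{on }\mathbb R.\tag{4}$$

Finally, for $0\le\alpha<1$ let $\lambda(\alpha)=2\ln\tan\frac{\pi(1+\alpha)}4$. Then
$$\sinh\frac{\lambda(\alpha)}2=\tan\frac{\pi\alpha}2,\qquad\lambda'(\alpha)=\pi\sec\frac{\pi\alpha}2,\qquad\lambda(\alpha)=\pi\alpha+\frac{\pi^3\alpha^3}{24}+O(\alpha^5)\ \text{ as }\alpha\to0.\tag{5}$$

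## 3. Complexity analysis

The two main theorems bound the complexity from above and from below.

**Theorem 1.** There is an absolute constant $C$ such that $Q_0(n)\le L+CL^{1/3}$ for all $n\ge2$.

**Theorem 2.**

(a) For all $n$, $k$, and $0<\alpha<1$,
$$P(n,k)\le\frac{e^{k\lambda(\alpha)}\,n^{-\alpha}}{(1-\alpha)\cos(\pi\alpha/2)}.$$

(b) Fix $x\in\mathbb R$. If $n\to\infty$ and $k=L+(x+o(1))(L/6)^{1/3}$, then
$$\limsup P(n,k)\le\inf_{s>0}\frac{\exp(sx+s^3/4)}{(1+s)^{3/2}}.$$

### 3.1. Discussion

Informally, an algorithm has to carry a probability distribution on the log-frequency axis from $-\ln n$ to $0$. A very wide distribution can advance by almost $\pi$ per query. One of width $W$ is slower by order $W^{-2}$, and creating and removing that width takes order $W$ queries. The overhead $L/W^2+W$ is smallest when $W$ has order $L^{1/3}$. The same balance occurs for branching Brownian motion with absorption [11].

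Theorem 1 follows this plan with a compactly supported profile, so that no probability is left behind. Theorem 2(a) limits the speed, which already gives the leading constant. Part (b) also accounts for the cost of being narrow. Its extra factor $(1+s)^{-3/2}$ is what forces a positive second-order term.

### 3.2. Proofs

For vectors $a_0,\dots,a_{n-1}$, let $A$ and $\tilde A$ be the operators with columns $a_j$ and $O_ja_j$.

**Fact 3.** Let $M$ be a Gram matrix of unit vectors. If $M\succeq A^*A$, then $M\to M-A^*A+\tilde A^*\tilde A$.

*Proof.* Put $B=(M-A^*A)^{1/2}$, and place its columns $b_j$ in an unused idle subspace. The states $a_j\oplus b_j$ have Gram matrix $M$. The query sends them to $O_ja_j\oplus b_j$. ∎

We use the following vectors. Given $g_1,g_2\in H^2$, let $c(d)$ be the coefficient of $z^d$ in $g_1+\overline{zg_2}$ on the circle, and set $a_j=\sum_ic(i-j)|i\rangle$. The query negates the coefficients with $d\ge0$, which are those of $g_1$. Hence
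$$A^*A=T\big(|g_1+\overline{zg_2}|^2\big),\qquad\tilde A^*\tilde A=T\big(|g_1-\overline{zg_2}|^2\big).\tag{6}$$
Both symbols will be even whenever we use (6).

**Lemma 4.** If admissible $F,\tilde F$ satisfy (STEP), then $T(\operatorname{Re}F)\to T(\operatorname{Re}\tilde F)$.

*Proof.* The function $\Delta=F-\tilde F$ vanishes at $0$. Factor it as $\Delta=4zg_1g_2$ with $|g_1|^2=|g_2|^2=|\Delta|/4$. Then
$$|g_1\pm\overline{zg_2}|^2=\tfrac12\big(|\Delta|\pm\operatorname{Re}\Delta\big).$$
By (STEP), the expression with the plus sign is at most $\operatorname{Re}F$. So Fact 3 applies, and it changes the symbol by $-\operatorname{Re}\Delta$. ∎

The next lemma supplies two kinds of moves. The first is slow but can change the shape of a measure. The second is a translation at nearly full speed.

**Lemma 5.**

(a) If $\mu,\tilde\mu$ have a coupling supported on $|u-\tilde u|\le1$, they satisfy (4).

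(b) There is an absolute constant $p\ge4$ with the following property. For $0<\beta\le1/(2p)$, let
$$\chi(u)=\cos(\beta u)\,\mathbf 1_{|\beta u|\le\pi/2},\qquad\ell=\pi(1-2p^2\beta^2).$$
Then any two translates of the density proportional to $\chi^p$ that are a distance $\ell$ apart satisfy (4).

*Proof.* (a) If $|y-\tilde y|\le1$, then
$$|\tanh y-\tanh\tilde y|=\frac{|\sinh(y-\tilde y)|}{\cosh y\cosh\tilde y}\le2\sqrt{\operatorname{sech}y\,\operatorname{sech}\tilde y}.$$
Take $y=v-u$ and $\tilde y=v-\tilde u$, integrate over the coupling, and apply Cauchy–Schwarz.

(b) Condition (4) is homogeneous and translation invariant, so consider $\mu_\pm(u)=\chi^p(u\mp\ell/2)$. Define the probability density
$$K_\ell(v)=\frac{\tanh(v+\ell/2)-\tanh(v-\ell/2)}{2\ell}.$$
The left side of (4) equals $2\ell\,K_\ell*\chi^p$. By Cauchy–Schwarz, the right side is at least $2\pi\,K*\sqrt{\mu_+\mu_-}$.

Section 7.1 proves that there is an absolute constant $c_0>0$ such that, for $0<\ell\le\pi$,
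$$K-K_\ell=\Phi_\ell''\qquad\text{for a function with}\qquad c_0K\le\Phi_\ell\le2K.\tag{7}$$
Choose $p\ge4$ with $c_0(p-1)\ge\pi^2/4$. The function $\chi^p$ is $C^2$, and
$$(\chi^p)''=\beta^2\big[p(p-1)\chi^{p-2}-p^2\chi^p\big].$$
Since $K_\ell*\chi^p=K*\chi^p-\Phi_\ell*(\chi^p)''$, we obtain
$$K_\ell*\chi^p\le(1+2p^2\beta^2)\,K*\chi^p-\frac{\pi^2}4p\beta^2\,K*\chi^{p-2}.$$
Multiply by $\ell/\pi=1-2p^2\beta^2$, which is at least $1/2$. This gives
$$\frac\ell\pi K_\ell*\chi^p\le K*\Big(\chi^p-\frac{\pi^2}8p\beta^2\chi^{p-2}\Big).$$
On the other hand, convexity of $y\mapsto y_+^{p/2}$ gives
$$\sqrt{\mu_+\mu_-}=\big(\chi^2-\sin^2(\beta\ell/2)\big)_+^{p/2}\ge\chi^p-\frac{\pi^2}8p\beta^2\chi^{p-2}.$$
The last two inequalities prove (4). ∎

*Proof of Theorem 1.* It suffices to treat large $n$. Put $R=\ln(10n-1)$ and $\beta=R^{-1/3}$. The algorithm has four stages.

1. Reach $T(\operatorname{Re}F_{-R})$ with two queries, as in Section 7.2. The measure is now the point mass at $-R$.
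2. Spread this mass into the profile of Lemma 5(b), centered at $-R$. Each point moves by at most $\pi/(2\beta)$, so $\lceil\pi/(2\beta)\rceil$ moves of type (a) suffice.
3. Translate the profile to the right $\lfloor R/\ell\rfloor$ times, using moves of type (b).
4. Contract it to the point mass at $0$, using $\lceil\pi/(2\beta)+\pi\rceil$ moves of type (a).

By Lemma 4, each move costs one query. The final Gram matrix is $T(1)=I$, so a measurement identifies $j$ with certainty. The number of queries is at most
$$\frac{R}{\pi(1-2p^2\beta^2)}+\frac\pi\beta+O(1)=L+O(L^{1/3}).\qquad∎$$

For the lower bound, fix any $k$-query algorithm. We may assume that its amplitudes are real, by storing real and imaginary parts in an extra qubit. Define
$$S_t(\theta)=\frac1n\Big\|\sum_je^{ij\theta}\psi_j^t\Big\|^2,\qquad\rho_t(v)=S_t(\theta)K(v),\qquad m_t(\zeta)=\int e^{\zeta v}\rho_t(v)\,dv.$$
The function $S_t$ is even, bounded, and has mean $1$. So $\rho_t$ is a probability density, and $m_t$ is analytic for $|\operatorname{Re}\zeta|<1$.

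**Lemma 6.** For $1\le t\le k$ there is a real function $J_t$ with $|J_t|\le\sqrt{\rho_{t-1}\rho_t}$ and
$$m_t(\zeta)-m_{t-1}(\zeta)=2\tan\frac{\pi\zeta}2\int e^{\zeta v}J_t(v)\,dv,\qquad|\operatorname{Re}\zeta|<1.\tag{8}$$
In particular, $m_t(\alpha)\le e^{\lambda(\alpha)}m_{t-1}(\alpha)$ for $0<\alpha<1$.

*Proof.* The polynomial
$$G_t(z)=1+\frac2n\sum_{j<j'}\langle\psi_j^t,\psi_{j'}^t\rangle z^{j'-j}$$
is admissible, and its real part on the circle is $S_t$. Let $\psi_{j,i}$ be the component of $\psi_j^{t-1}$ with query index $i$. For $|z|=1$, put
$$X_i=\sum_{j\le i}z^j\psi_{j,i},\qquad Y_i=\sum_{j>i}z^j\psi_{j,i}.$$
For $j<j'$, the oracles $O_j$ and $O_{j'}$ differ exactly when $j\le i<j'$. Therefore
$$\Delta:=G_{t-1}-G_t=\frac4n\sum_i\langle X_i,Y_i\rangle,\qquad S_{t-1}+S_t=\frac2n\sum_i\big(\|X_i\|^2+\|Y_i\|^2\big).$$
So (STEP) holds. By (3), the function $J_t=\frac12K\operatorname{Im}\Delta$ satisfies the stated bound.

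The function $\big(\frac{1-z}{1+z}\big)^\zeta\Delta(z)$ belongs to $H^1$ and vanishes at $0$, so its boundary mean is zero. At $z=e^{\pm i\theta}$, its two factors are $e^{\zeta v}e^{\mp i\pi\zeta/2}$ and $\operatorname{Re}\Delta(e^{i\theta})\pm i\operatorname{Im}\Delta(e^{i\theta})$. Adding the two half-circles gives
$$\int_0^\pi e^{\zeta v}\Big[\cos\frac{\pi\zeta}2\,\operatorname{Re}\Delta+\sin\frac{\pi\zeta}2\,\operatorname{Im}\Delta\Big]d\theta=0,$$
which is (8).

For $\zeta=\alpha$, Cauchy–Schwarz yields $m_t-m_{t-1}\le2\tan(\pi\alpha/2)\sqrt{m_tm_{t-1}}$. The last claim now follows from (5). ∎

**Lemma 7.** If the algorithm has success probability $P>0$, then for $0<\alpha<1$,
$$m_0(\alpha)\le\frac{n^{-\alpha}}{1-\alpha},\qquad m_k(\alpha)\ge P\cos\frac{\pi\alpha}2.$$

*Proof.* The function $S_0$ is the Fejér kernel, so $S_0\le\min\{n,\ 1/(n\sin^2(\theta/2))\}$. It follows that $\rho_0(v)\le\frac2\pi e^{-|v+\ln n|}$. Hence
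$$n^\alpha m_0(\alpha)\le1+\frac2\pi\int_0^\infty(e^{\alpha y}-1)e^{-y}\,dy\le\frac1{1-\alpha}.$$

The vectors $e_j=\Pi_j\psi_j^k/\|\Pi_j\psi_j^k\|$ are orthonormal, so $\|\sum_jz^je_j\|=\sqrt n$ on the circle. Parseval's identity and Cauchy–Schwarz give
$$\sqrt P\le\frac1n\sum_j\langle e_j,\psi_j^k\rangle\le\frac1{2\pi}\int_{-\pi}^{\pi}\sqrt{S_k}\,d\theta=\int\sqrt{\rho_kK}\,dv\le\sqrt{m_k(\alpha)\sec\frac{\pi\alpha}2}.\qquad∎$$

We next show that a step of Lemma 6 can be nearly tight only if the distribution is wide. For given $t$ and $\alpha$, define
$$\delta=\ln\frac{m_t(\alpha)}{m_{t-1}(\alpha)},\qquad\eta=1-\frac{\sinh(\delta/2)}{\tan(\pi\alpha/2)},\qquad\sigma^2=(\ln m_t)''(\alpha).\tag{9}$$
By Lemma 6, $\eta\ge0$.

**Lemma 8.** Fix $C>0$ and let $\omega\to0$. If $0<\alpha\le C\omega$, $\eta\le C\omega^2$, and $\sigma\le C/\omega$, then
$$8\eta\sigma^2\ge\pi^2-O(\sqrt\omega),$$
where the implied constant depends only on $C$.

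*Proof.* Put
$$q_0=\frac{e^{\alpha v}\rho_{t-1}}{m_{t-1}(\alpha)},\qquad q_1=\frac{e^{\alpha v}\rho_t}{m_t(\alpha)},\qquad q_*=\frac{e^{\alpha v}J_t}{\sqrt{m_{t-1}(\alpha)m_t(\alpha)}}.$$
Then $q_0,q_1$ are probability densities, $q_1$ has variance $\sigma^2$, and $|q_*|\le\sqrt{q_0q_1}$. Let $\bar v$ be the mean of $q_1$, and write $\hat q=\int e^{i\xi(v-\bar v)}q\,dv$. At $\zeta=\alpha+i\xi$, identity (8) becomes
$$\cosh\frac\delta2\,(\hat q_1-\hat q_0)+\sinh\frac\delta2\,(\hat q_1+\hat q_0)=2\tan\frac{\pi(\alpha+i\xi)}2\,\hat q_*.\tag{10}$$
Taking $\xi=0$ gives $\int q_*=1-\eta$. Consequently
$$\|\sqrt{q_1}-\sqrt{q_0}\|_2^2\le2\eta,\qquad\|q_0+q_1-2q_*\|_1=2\eta,\qquad\|q_1-q_0\|_1\le2\sqrt{2\eta}.\tag{11}$$

Now take $\xi=\omega^{3/2}$. By (9), $\sinh(\delta/2)=\pi\alpha/2+O(\omega^3)$ and $\cosh(\delta/2)=1+O(\omega^2)$. Substituting these estimates and (11) into (10) gives
$$\hat q_1-\hat q_0=\frac{i\pi\xi}2(\hat q_1+\hat q_0)+O(\omega^3).$$
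We have $|\hat q_1-1|\le\xi^2\sigma^2/2=O(\omega)$, and then $\hat q_0=1+O(\omega)$ by (11). Thus
$$|\hat q_1-\hat q_0|=\pi\xi\,(1+O(\omega)).$$

For an upper bound on the same quantity, integrate $e^{i\xi(v-\bar v)}-1$ against
$$q_1-q_0=2\sqrt{q_1}\,(\sqrt{q_1}-\sqrt{q_0})-(\sqrt{q_1}-\sqrt{q_0})^2.$$
Cauchy–Schwarz and (11) give $|\hat q_1-\hat q_0|\le2\xi\sigma\sqrt{2\eta}+4\eta$. Dividing by $\xi$ yields $2\sigma\sqrt{2\eta}\ge\pi-O(\sqrt\omega)$. ∎

The variance in Lemma 8 is a second derivative of the quantity we want to bound. This allows a maximum-principle argument. Set
$$\omega=\frac1\pi\Big(\frac6k\Big)^{1/3},\qquad W_t(s)=\ln m_t(\omega s)+\omega s\,(\ln n-\pi t).$$

**Lemma 9.** For fixed $s_0>0$ and $k\to\infty$,
$$W_k(s_0)\le\frac{s_0^3}4-\frac32\ln(1+s_0)+o(1),$$
uniformly in $n$ and in the algorithm.

*Proof.* For bounded $s$, (5) gives
$$\lambda(\omega s)=\pi\omega s+\frac1k\Big(\frac{s^3}4+O(\omega^2)\Big).\tag{12}$$
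Together with Lemmas 6 and 7, this implies
$$W_t(s)\le\frac tk\cdot\frac{s^3}4+O(\omega).\tag{13}$$

Fix $0<\kappa<1/2$. For $0\le\tau\le1$, put $w=(\tau+\kappa^3)^{1/3}$ and define the barrier
$$V(\tau,s)=\frac{w^3s^3}4-\frac32\ln(1+ws)+\frac32\kappa s+\kappa(1+\tau).$$
With $\Gamma=\frac32w^2(1+ws)$, differentiation gives
$$V_\tau=\frac{s^3}4-\frac{3s}{4\Gamma}+\kappa,\qquad V_{ss}=\frac32w^2\Big(ws+\frac1{(1+ws)^2}\Big)\le\Gamma.\tag{14}$$

We have $V(0,s)\ge\kappa$ for all $s\ge0$. Choose $s_1\in(0,s_0)$ small and $s_2>s_0$ large, so that $V(\tau,s)-\tau s^3/4\ge\kappa/2$ for $s\in\{s_1,s_2\}$ and all $\tau$. The choice of $s_2$ is possible because this difference contains the term $\kappa^3s^3/4$. Below, implied constants depend only on $\kappa,s_1,s_2$.

We claim that for large $k$,
$$W_t(s)\le V(t/k,s)\qquad\text{for }0\le t\le k,\quad s_1\le s\le s_2.$$
Suppose instead that the difference has a positive maximum at $(t,s)$. By (13), $t\ge1$ and $s_1<s<s_2$. Use the notation (9) with $\alpha=\omega s$, and evaluate $\Gamma$ at $(t/k,s)$.

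Maximality in $s$ gives
$$\omega^2\sigma^2=W_t''(s)\le\Gamma.\tag{15}$$
Maximality in $t$ gives
$$\delta-\pi\alpha=W_t(s)-W_{t-1}(s)\ge V_\tau/k-O(k^{-2}).$$
Combining this with (12), (14), and Lemma 6, we get
$$0\le\lambda(\alpha)-\delta\le\frac1k\Big(\frac{3s}{4\Gamma}-\kappa+O(\omega^2)\Big).$$
In particular, $\delta>0$ for large $k$. Convexity of $\sinh$ on $[0,\infty)$ and the identity $1/k=\pi^3\omega^3/6$ now yield
$$0\le\eta\le\frac{\lambda(\alpha)-\delta}{2}\coth\frac{\lambda(\alpha)}2\le\frac{\pi^2\omega^2}{8\Gamma}\Big(1-\frac{4\kappa\Gamma}{3s}+O(\omega^2)\Big).\tag{16}$$

Since $\Gamma/s\ge\frac32\kappa^3$, inequalities (15) and (16) imply
$$8\eta\sigma^2\le\pi^2(1-2\kappa^4)+O(\omega^2).$$
They also verify the hypotheses of Lemma 8, whose conclusion contradicts this bound for large $k$. The claim follows.

Thus $W_k(s_0)\le V(1,s_0)$ for large $k$. Letting $\kappa\to0$ completes the proof. ∎

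*Proof of Theorem 2.* Iterating Lemma 6 and applying Lemma 7 gives (a).

For (b), fix $s>0$. Lemma 7 with $\alpha=\omega s$ gives
$$\ln P\le W_k(s)+\pi\omega s(k-L)+o(1).$$
Here $\pi\omega(k-L)\to x$, so Lemma 9 gives the stated bound. ∎

## 4. Applications

### 4.1. Exact and bounded-error search

**Corollary 10.** For fixed $0\le\varepsilon<1$,
$$L+\big(c(\varepsilon)-o(1)\big)(L/6)^{1/3}\ \le\ Q_\varepsilon(n)\ \le\ L+CL^{1/3},$$
where $c(\varepsilon)$ is the finite number
$$c(\varepsilon)=\sup_{s>0}\frac{\frac32\ln(1+s)-\frac14s^3+\ln(1-\varepsilon)}s.$$
Moreover, $c(0)=3/2$, $c(1/3)>0.43$, and $c(1/2)>0.09$. In particular, (1) holds.

*Proof.* The upper bound is Theorem 1. For the lower bound, let $x<c(\varepsilon)$ and $k=\lfloor L+x(L/6)^{1/3}\rfloor$. Theorem 2(b) gives $P(n,k)<1-\varepsilon$ for large $n$, so $Q_\varepsilon(n)>k$.

The inequality $\ln(1+s)\le s$ gives $c(\varepsilon)\le3/2$. The three stated values follow by taking $s\to0$, $s=3/4$, and $s=1$, respectively. Finally, $c$ is nonincreasing, so it is positive on $[0,1/2]$. ∎

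### 4.2. Search with too few queries

With a fixed fraction of the necessary queries, the success probability decays as a power of $n$. Theorem 2(a) gives the correct power.

**Theorem 11.** Fix $0<b<1$, and let
$$E(b)=\frac2\pi\Big(\arccos b-b\operatorname{arcosh}\frac1b\Big).$$
There are constants $c_b,C_b>0$ such that, for large $n$,
$$\frac{c_b}{\ln n}\,n^{-E(b)}\le P(n,\lfloor bL\rfloor)\le C_b\,n^{-E(b)}.$$

*Proof.* If $\cos(\pi\alpha/2)=b$, then $E(b)=\alpha-b\lambda(\alpha)/\pi$. So the upper bound is Theorem 2(a). For the lower bound, we move a single wave packet and leave the rest of the state idle.

*One query.* Let $\phi(v)=\int h(\xi)e^{i\xi v}\,d\xi$ be real, with $h(\xi)=O(e^{-\xi^2})$. Let $U$ be the Fourier multiplier $\tan(\frac\pi4-\frac{i\pi\xi}2)$. It has modulus $1$ and preserves this class of functions. Define
$$\Psi(y)=\int\frac{h(\xi)e^{i\xi y}}{\cos(\frac\pi4-\frac{i\pi\xi}2)}\,d\xi,\qquad g(z)=\sqrt{\frac\pi2}\;\frac{\Psi\big(\ln\frac{1-z}{1+z}\big)}{\sqrt{1-z^2}}.$$
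The function $\Psi$ is entire, real on $\mathbb R$, and bounded for $|\operatorname{Im}y|\le\pi/2$. So $g$ belongs to $H^1$ and has real coefficients. For $0<\theta<\pi$,
$$e^{i\theta/2}g(e^{i\theta})=\frac{e^{i\pi/4}\Psi(v-i\pi/2)}{2\sqrt{K(v)}}=\frac{\phi(v)+i\,U\phi(v)}{2\sqrt{K(v)}}.$$
Hence $g\in H^2$. Taking $g_1=g_2=g$ in (6) gives
$$A^*A=T(\phi^2/K),\qquad\tilde A^*\tilde A=T\big((U\phi)^2/K\big).$$

*The algorithm.* Let $\gamma(v)=\pi^{-1/2}e^{-v^2/4}$, so that $\gamma^2\le K$. Put $R=\ln(10n-1)$, $\phi_0(v)=\gamma(v+R)$, and $t=\lfloor bL\rfloor-2$. By Section 7.2, two queries reach the symbol
$$\operatorname{Re}F_{-R}=\frac{K(v+R)}{K(v)}\ge\frac{\phi_0^2}K.$$
Applying Fact 3 a further $t$ times reaches
$$S=\operatorname{Re}F_{-R}-\frac{\phi_0^2}K+\frac{(U^t\phi_0)^2}K\ \ge\ \frac{(U^t\phi_0)^2}K.$$
Realize $T(S)$ by the shifts of the sequence whose Fourier series is $\sqrt S$, and measure the position. On every input, the amplitude of the correct answer is
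$$\int\sqrt S\,K\,dv\ \ge\ |\langle U^t\phi_0,\gamma\rangle|.$$

*The amplitude.* By Plancherel's theorem and the substitution $\zeta=-2i\xi$, this inner product is a fixed nonzero multiple of
$$\int_{\operatorname{Re}\zeta=0}\tan^t\frac{\pi(1+\zeta)}4\;e^{-R\zeta/2+\zeta^2/2}\,d\zeta.$$
Move the contour to $\operatorname{Re}\zeta=\alpha$, where now $\cos(\pi\alpha/2)=\pi t/R$. Since $\pi t/R=b+O(1/\ln n)$, the point $\alpha$ stays in a compact subset of $(0,1)$, and no pole is crossed.

By (5), $t\lambda'(\alpha)=R$ and $\lambda''(\alpha)>0$. So $\alpha$ is a nondegenerate saddle point of the exponent $(t\lambda(\zeta)-R\zeta)/2$. On the new contour, with $\zeta=\alpha+iy$,
$$\Big|\tan\frac{\pi(1+\zeta)}4\Big|^2=\frac{\cosh(\pi y/2)+\sin(\pi\alpha/2)}{\cosh(\pi y/2)-\sin(\pi\alpha/2)}$$
is strictly decreasing in $|y|$, and $e^{\zeta^2/2}$ is integrable. The saddle-point method therefore shows that the integral has modulus $\Theta\big(t^{-1/2}e^{(t\lambda(\alpha)-R\alpha)/2}\big)$. Finally,
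$$t\lambda(\alpha)-R\alpha=-R\,E(\pi t/R)=-E(b)\ln n+O(1).$$
Squaring the amplitude gives the result. ∎

## 5. Comparison with computed values

The table shows the largest list sizes for which exact $k$-query algorithms were found in [4, 5]. These values are not used in any proof.

| $k$ | $n$ | $k-L$ | $\frac32(L/6)^{1/3}$ |
|---|---|---|---|
| 2 | 6 | 1.43 | 0.68 |
| 3 | 56 | 1.72 | 0.90 |
| 4 | 605 | 1.96 | 1.05 |
| 5 | 7265 | 2.17 | 1.17 |

The gap $k-L$ grows slowly and stays above the asymptotic lower bound of Corollary 10. Four values cannot distinguish a bounded gap from an unbounded one, but the corollary shows that the growth never stops.

## 6. Conclusion

Exact and bounded-error quantum ordered search both take $\frac1\pi\ln n+\Theta((\ln n)^{1/3})$ queries. Shift-invariant majorants and square-root padding reduce the design of an exact algorithm to a scalar inequality, and the same inequality constrains every algorithm.

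We have determined the order of the second term but not its coefficient. Whether $(Q_\varepsilon(n)-L)/L^{1/3}$ converges, and to what, remains open. Our bounds count queries only, and we make no claim about gate complexity.

## 7. Appendix

### 7.1. The kernel inequality

We prove (7). Let $Z$ have density $K$. Let $Y$ have density $\frac12\operatorname{sech}^2$, and let $X$ be uniform on $[-1,1]$ and independent of $Y$. Then $Y+\ell X/2$ has density $K_\ell$. The even function
$$\Phi_\ell(v)=\tfrac12\big(\mathbb E|Z-v|-\mathbb E|Y+\ell X/2-v|\big)$$
satisfies $\Phi_\ell''=K-K_\ell$. All these variables are centered, so for $v\ge0$,
$$\Phi_\ell(v)=\mathbb E(Z-v)_+-\mathbb E(Y+\ell X/2-v)_+\le\frac2\pi e^{-v}\le2K(v).$$
The same formula shows that $\Phi_\pi(v)/K(v)\to1$ as $v\to\infty$, because its second term is $O(e^{-2v})$.

The function $\ell\mapsto\mathbb E|Y+\ell X/2-v|$ is even and convex. Hence $\Phi_\ell\ge\Phi_\pi$ for $0<\ell\le\pi$. By continuity, it remains to show that $\Phi_\pi>0$ everywhere.

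We have $\mathbb E|Z|=4G/\pi>1.16$, where $G$ is Catalan's constant. For $h>0$, we also have $\mathbb E|y+hX|\le h/2+y^2/(2h)$. Since $\mathbb EY^2=\pi^2/12$, this gives
$$\mathbb E|Y+\pi X/2|\le\pi/3<1.05.$$
So $\Phi_\pi(0)>0$.

Next, $\pi K_\pi(v)=\sinh\pi/(\cosh2v+\cosh\pi)$. Therefore $\Phi_\pi''$ has the sign of
$$2\cosh^2v-\sinh\pi\,\cosh v+\cosh\pi-1.$$
This is a convex quadratic in $\cosh v$. It is positive at $\cosh v=1$ and negative at $\cosh v=2$. So for $v\ge0$ it is negative on exactly one bounded interval $(v_1,v_2)$.

On $[0,v_1]$, the function $\Phi_\pi$ is convex with zero initial slope, so it is positive. On $[v_2,\infty)$, it is strictly convex and tends to $0$, so it is positive. On $[v_1,v_2]$, it is concave with positive endpoint values. This proves (7).

### 7.2. The first two queries

Let $n\ge2$, $\nu=1/(5n)$, and $r=1-\nu$. This value of $r$ corresponds to $u=-R$, where $R=\ln(10n-1)$. We show that two queries reach $T(\operatorname{Re}F_{-R})$.

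For the first query, put squared amplitude $(1-r^n)/(2n)$ on each index $0,\dots,n-1$, and leave the rest idle. The resulting Gram matrix has entries $1-|j-j'|(1-r^n)/n$. It equals $T(\operatorname{Re}F)$ for $F=F_{-R}+\Delta$, where
$$\Delta(z)=2\sum_{d=0}^ne(d)z^d,\qquad e(d)=1-\frac dn(1-r^n)-r^d.$$

We have $e(0)=e(n)=0$, and the interior second differences of $e$ lie in $[-\nu^2,0]$. Thus $0\le e\le n^2\nu^2/8$. Extend $e$ by zero. Its second differences sum to zero and are nonnegative at $0$ and $n$, so their absolute values sum to at most $2n\nu^2$. On the circle, it follows that
$$|\Delta|\le\frac{n^3\nu^2}4,\qquad|1-z|^2|\Delta|\le4n\nu^2.$$
Since $|1-rz|^2=\nu^2+r|1-z|^2$, we obtain
$$|1-rz|^2|\Delta|\le\nu\Big(\frac{(n\nu)^3}4+4n\nu\Big)\le\nu\le1-r^2.$$
In other words, $|\Delta|\le\operatorname{Re}F_{-R}$. So $F$ is admissible, and the pair $F,F_{-R}$ satisfies (STEP). Lemma 4 supplies the second query.
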